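\documentclass[12pt]{article}
\usepackage[a4paper, total={6.3in, 8.9in}]{geometry}
\usepackage{mathptmx}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}

\title{Below Nisan's Seed Length for Branching Programs of Polylogarithmic Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
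We give a pseudorandom generator for arbitrary read-once branching programs of length $n$ and width $\polylog(n)$, with error $1/\poly(n)$ and seed length
\[
O\!\left(\log^2 n\cdot\frac{\log\log\log n}{\log\log n}\right),
\]
that is computable in space $\polylog(n)$. This is shorter than the $O(\log^2 n)$ seed of Nisan (Combinatorica 1992). It is also below the lower bound for spectral analyses of the INW generator, which Cohen, Doron, and Goldgraber (2026) recently matched for permutation programs.

The result is one point on a tradeoff. For any $R$ between the width and the length, an advice string of $\poly(R)\cdot\log n$ bits shortens Nisan's seed by a factor of $\log R/\log\log\log n$. The same string works for all programs, almost every string works, and one can be found in space $\poly(R,\log n)$. For width $2^{\log^\gamma n}$ this gives seed length $\widetilde O(\log^{2-\gamma}n)$ in space $n^{o(1)}$.

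The proof reduces long programs to programs that read few short symbols, and reuses one generator for the latter throughout the recursion. Our generator is not explicit in the strictest sense: finding the advice takes space polynomial, rather than linear, in the seed length when the width is polylogarithmic. We obtain no improvement for polynomial width.
\end{abstract}

\tableofcontents

\section{Introduction}

On a fixed input, a randomized algorithm with little memory is a \emph{read-once branching program} (BP; see Definition~\ref{def:bp}) in its coin tosses. A \emph{pseudorandom generator} (PRG) for BPs replaces these coins by a short seed, without looking at the algorithm. For decades, such generators were the main line of attack on the $\mathbf{BPL}$ vs.\ $\mathbf{L}$ problem.

A proof that $\mathbf{BPL}=\mathbf{L}$ has now been announced~\cite{OpenAI}. That proof works with the transitions of the given program and does not produce a generator. So the black-box question remains: how short can the seed be if a single, efficiently described generator has to serve every program?

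For length $n$, width $w$ and error $\eps$, a random function with seed length $O(\log(nw/\eps))$ is a PRG, but it takes $\poly(nw/\eps)$ bits to describe. The generators of Nisan~\cite{Nis92} and of Impagliazzo, Nisan, and Wigderson~\cite{INW94} have seed length
\[
O\bigl(\log n\cdot\log(nw/\eps)\bigr).
\]
Both are recursive. Each level merges pairs of adjacent blocks of the program and spends $\Theta(\log(nw/\eps))$ fresh bits to do so, and there are $\log n$ levels.

Much is known when the program has additional structure. For permutation BPs, a line of work~\cite{KNP11,De11,Ste12} led to the recent analysis of Cohen, Doron, and Goldgraber~\cite{CDG26}, who showed that the INW generator needs a seed of only
\[
O\bigl(\log n\cdot\log(w/\eps)\bigr)
\]
bits. Hoza, Pyne, and Vadhan~\cite{HPV24} had shown that no analysis based on spectral expansion alone can do better. For regular BPs~\cite{BRRY14} and for width $3$~\cite{MRT19}, the same bound is known up to lower-order factors.

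All of these bounds contain the product $\log n\cdot\log(1/\eps)$, so none of them improves on $\log^2 n$ when $\eps=1/n$. Doron and Hoza~\cite{DH25} showed that lowering the exponent in this regime, even for permutation BPs of width $6$, would have further consequences. For general programs, small errors matter even if the target error is constant. A program of width $O(\log n)$ can amplify an inverse-polynomial bias in its input to a constant~\cite{BGZ21}, so a generator must be very accurate on short stretches of such a program. This makes width $\log n$ and above a natural test for any new method.

\subsection{Our Result}

We go below $\log^2 n$ for all programs of polylogarithmic width, at inverse-polynomial error, with no assumption on the transitions.

\begin{theorem}[Main result; informal]\label{thm:informal}
Let $w\le R\le n$ and $\eps=1/\poly(n)$. There is a PRG that $\eps$-fools all length-$n$ width-$w$ BPs, has seed length
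\[
O\!\left(\log^2 n\cdot\frac{\log\log\log n}{\log R}\right),
\]
and is computable deterministically in space $\poly(R,\log n)$. The space is used to find an advice string of $\poly(R)\cdot\log n$ bits. Given that string, each output bit takes time $\poly(R,\log n)$.
\end{theorem}

Theorem~\ref{thm:main} is the formal statement, and it covers every $\eps$. Taking $R=\polylog(n)$ gives seed length $o(\log^2 n)$ for polylogarithmic width, in polylogarithmic space. Taking $R=2^{\log^\gamma n}$, for a constant $0<\gamma<1$, gives seed length $\widetilde O(\log^{2-\gamma}n)$ for width $2^{\log^\gamma n}$, in space $n^{o(1)}$. We know of no published generator for these widths that has seed length $o(\log^2 n)$ and is computable in space $n^{o(1)}$.

\paragraph{Where this falls short.}
A PRG is usually called explicit if it is computable in polynomial time, or in space linear in its seed length. For polylogarithmic width, our search for the advice takes quasi-polynomial time and space polynomial in the seed length. We could not remove the search, except for very small widths (Remark~\ref{rem:narrow}). For width $n^{\Omega(1)}$ the theorem says nothing beyond the probabilistic method. An explicit generator with seed length $o(\log^2 n)$ for polynomial width remains open. Section~\ref{sec:open} isolates the object that the advice stands in for.

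\subsection{Other Related Work}\label{sec:related}

Nisan's bound can be improved when the width is much \emph{larger} than $n/\eps$. Nisan and Zuckerman~\cite{NZ96} obtained seed length $O(\log w)$ for $n=\polylog(w)$ and moderate error. Armoni~\cite{Arm98} interpolated between their generator and Nisan's. Our theorem concerns the opposite regime. Weighted PRGs~\cite{BCG20} decouple the error from the length, but for general programs they still have a $\log^2 n$ term~\cite{Hoz21}. For permutation BPs, Pyne and Vadhan~\cite{PV21} obtained a weighted PRG with seed length $\widetilde O(\log^{3/2}n)$. Near-optimal PRGs at small error are known for special classes, including combinatorial rectangles and Fourier shapes~\cite{GMRTV12,GKM18,GY20}, constant-width monotone programs~\cite{DMRTV21}, and products over a fixed $p$-group~\cite{LV25}.

Several of our ingredients are borrowed. Proposition~\ref{prop:noise} is a matrix form of the principle that bounded independence plus noise is pseudorandom~\cite{GMRTV12,HLV18}. Its proof cuts each term after a fixed number of deviations, as Forbes and Kelley~\cite{FK18} do. Shrinking the alphabet while the independence grows (Lemma~\ref{lem:halve}) is the method of~\cite{CRSW13,GMRTV12,GKM18,GY20}. The outer recursion is Nisan's, in the form given by Armoni. Alternating reductions of length and of alphabet also appear in the weighted setting in the work of Cheng and Wu~\cite{CW26}. Searching in polynomial space for an object that defeats all tests of a fixed polynomial size goes back to Kannan~\cite{Kan82}. What we add is the reduction of Section~\ref{sec:block}, which lets such an object be used at every level of the recursion.

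\subsection{Proof Idea}

Let $K=\Theta(\log(n/\eps))$. There are few programs with polylogarithmically many layers, states and symbols, so exhaustive search finds a generator for them with seed length $O(K)$. Using this \emph{base generator} in place of an expander would merge $R$ blocks, rather than two, for $O(K)$ bits. That would save a factor of $\log R$.

The obstacle is the alphabet. After one level of the recursion, the symbol that a block reads is the seed of the generator for that block. It has $\Omega(K)$ bits, and the transition is an arbitrary function of it. There are $2^{\poly(n)}$ such functions, far too many to search through. Known methods shrink the alphabet at a cost of $O(K\log K)$ bits. For $R=\polylog(n)$, paying this at every level cancels the whole saving.

We therefore do not pass the seed of the base generator to the next level. Instead, we write each group of $R$ symbols as a \emph{shift} plus a small-bias \emph{noise} string. The noise is described by one short symbol, and only that symbol goes to the next level. After averaging over the noise, the shift changes the transition matrix of its group by a tiny amount. We expand the product of these matrices in the changes. Terms with many changes are negligible. Terms with few changes are computed by \emph{sparse} programs, which ignore most of their input, and those are few enough for the base generator to handle. So the base generator supplies the shifts.

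The expansion converges as long as the number of groups is small compared with the inverse of the bias. This allows about $\log K$ consecutive levels before the expensive alphabet reduction is needed, and its cost is shared among them.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and recalls standard tools. Section~\ref{sec:main} proves the main theorem, with the advice chosen at random. Section~\ref{sec:advice} finds the advice deterministically and derives the corollaries. Section~\ref{sec:open} discusses what is left.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, and $U$ denotes a uniform string of the appropriate length. For a $w\times w$ matrix $A$, let $\norm{A}=\max_u\sum_v|A_{uv}|$. This norm is submultiplicative. It equals $1$ for stochastic matrices and for matrices with a single nonzero entry equal to $1$. It also satisfies $\norm{A}^2\le w\norm{A}_F^2$, where $\norm{A}_F^2=\sum_{u,v}A_{uv}^2$.

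\subsection{Branching Programs}

\begin{definition}[Branching programs]\label{def:bp}
A width-$w$ length-$m$ BP over $\bits^b$ is a sequence of layers $P=(P_1,\dots,P_m)$. Each $P_i$ maps a symbol in $\bits^b$ to a $w\times w$ zero-one matrix with exactly one $1$ in each row. We write $P(x)=P_1(x_1)\cdots P_m(x_m)$. A start state $u$ and a set $A\subseteq[w]$ define the \emph{acceptance function} $x\mapsto\sum_{v\in A}P(x)_{uv}$.

Layer $i$ is \emph{active} if $P_i$ is not constant. The program is \emph{$k$-sparse} if it has at most $k$ active layers.
\end{definition}

\begin{definition}[Fooling]
A random string $Y$ \emph{$\eps$-fools} $P$ if $\norm{\EE P(Y)-\EE P(U)}\le\eps$. A generator $\eps$-fools a class of programs if its output on a uniform seed $\eps$-fools every member.
\end{definition}

The rows of $\EE P(Y)-\EE P(U)$ sum to zero. Hence $Y$ $\eps$-fools $P$ if and only if it changes the expectation of every acceptance function of $P$ by at most $\eps/2$. A generator also serves for shorter programs and shorter symbols, by truncating its output. When no alphabet is mentioned, it is $\bits$.

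\subsection{Small Bias and Bounded Independence}

A random string $Z\in\bits^N$ is \emph{$\beta$-biased}~\cite{NN93} if $|\EE(-1)^{\langle\alpha,Z\rangle}|\le\beta$ for all nonzero $\alpha\in\bits^N$. The powering construction of~\cite{AGHP92} has bias at most $N/2^{\ell/2}$ with seed length $\ell$. We use it in the following form.

\begin{theorem}[\cite{AGHP92}]\label{thm:aghp}
For every even $\ell$ and every $N\le 2^{\ell/4}$, there is a map $B_{\ell,N}\colon\bits^\ell\to\bits^N$ such that $B_{\ell,N}(U)$ is $2^{-\ell/4}$-biased. Each output bit is computable in time $\poly(\ell)$.
\end{theorem}

Evaluating a random polynomial of degree less than $d$ over a field of characteristic $2$ gives $M$ strings in $\bits^N$ that are uniform and $d$-wise independent. The seed has $O(d(N+\log M))$ bits, and each string is computable in time polynomial in this length. In both constructions the fields can be built in deterministic polynomial time~\cite{Sho90}.

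The next two lemmas are standard, and are proved in Appendix~\ref{sec:missing}.

\begin{lemma}\label{lem:fourier}
Let $Z\in\bits^N$ be $\beta$-biased and let $f\colon\bits^N\to[0,1]$.
\begin{enumerate}
\item For a uniform $\kappa\in\bits^N$, we have $\EE_\kappa\bigl(\EE_Z f(\kappa\oplus Z)-\EE f(U)\bigr)^2\le\beta^2\,\EE f(U)$.
\item If $f$ depends on at most $q$ bits, then $|\EE f(Z)-\EE f(U)|\le 2^{q/2}\beta$.
\end{enumerate}
\end{lemma}

\begin{lemma}[cf.~\cite{BR94}]\label{lem:tail}
Let $d$ be even, and let $Z_1,\dots,Z_M\in[0,1]$ be $d$-wise independent, each with mean $\mu$. Then, for every $\alpha>0$,
\[
\Pr\left[\Bigl|\frac1M\sum_i Z_i-\mu\Bigr|>\alpha\right]\le\left(\frac{d}{M\alpha^2}\right)^{d/2}.
\]
\end{lemma}

\section{Proof of Main Result}\label{sec:main}

This section proves the following theorem.

\begin{theorem}\label{thm:main}
Let $\max\{w,16\}\le R\le n$ and $0<\eps\le 1$, and put $L=\log(n/\eps)$. There are
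\[
a=O\bigl(R^{140}L\bigr),\qquad
s=O\!\left(L\cdot\log n\cdot\frac{\log\log L}{\log R}\right),
\]
and generators $G_X\colon\bits^s\to\bits^n$ indexed by $X\in\bits^a$, with the following properties.
\begin{enumerate}
\item For all but an $\eps$ fraction of the strings $X$, the generator $G_X$ $\eps$-fools every length-$n$ width-$w$ BP.
\item Given $X$ and the seed, any output bit of $G_X$ is computable in time $\poly(R,L)$.
\end{enumerate}
\end{theorem}

Section~\ref{sec:noise} proves the one analytic estimate that we need, and Section~\ref{sec:halve} uses it to shrink alphabets. Section~\ref{sec:base} constructs the base generator from the advice. Section~\ref{sec:block} turns it into a generator for a block of layers, and Section~\ref{sec:recursion} combines the blocks. We have not tried to optimize the constants.

\subsection{Shifts and Noise}\label{sec:noise}

We will feed layer $i$ the symbol $\kappa_i\oplus B(Y_i)$, where $\kappa_i$ is a shift and $B$ is a small-bias map. The following definition lists what the shifts have to satisfy.

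\begin{definition}[Adequate shifts]\label{def:adequate}
Let $P$ be a length-$m$ BP over $\bits^N$. An \emph{elementary function} of layer $i$ is a function
\[
x\longmapsto P_i(x\oplus z)_{uv}\cdot P_i(x\oplus z')_{u'v'},
\]
where $z,z'\in\bits^N$ and $u,v,u',v'$ are states. A random string $\kappa\in(\bits^N)^m$ is \emph{$(j,\eta)$-adequate} for $P$ if, for every $S\subseteq[m]$ with $|S|\le j$ and every choice of elementary functions $\phi_i$ of the layers $i\in S$,
\[
\Bigl|\EE\prod_{i\in S}\phi_i(\kappa_i)-\prod_{i\in S}\EE\phi_i(U)\Bigr|\le\eta .
\]
\end{definition}

Since the entries are $0$ or $1$, a single shifted entry $P_i(x\oplus z)_{uv}$ is also an elementary function.

\begin{proposition}\label{prop:noise}
Let $K$ and $\ell$ be powers of two with $2\le\ell\le 8K$, and put $j=8K/\ell$. Let $P$ be a $k$-sparse width-$w$ length-$m$ BP over $\bits^N$, where
\begin{equation}\label{eq:conditions}
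N\le 2^{\ell/4}
\qquad\text{and}\qquad
6w^2\max\{1,k/j\}\le 2^{\ell/8}.
\end{equation}
Let $\kappa$ be $(j,2^{-4K})$-adequate for $P$. Let $Y$ be independent of $\kappa$, and assume that $Y$ $\delta$-fools all $k$-sparse width-$w$ length-$m$ BPs over $\bits^\ell$. Then
\[
\bigl(\kappa_i\oplus B_{\ell,N}(Y_i)\bigr)_{i\in[m]}
\]
fools $P$ with error $\delta+2^{1-K}$.
\end{proposition}

\begin{proof}
Write $B=B_{\ell,N}$, $\beta=2^{-\ell/4}$ and $\eta=2^{-4K}$. Define
\[
T_i=\EE P_i(U),\qquad
M_i=\EE_{y\in\bits^\ell}P_i(\kappa_i\oplus B(y)),\qquad
E_i=M_i-T_i .
\]
For fixed $\kappa$, the layers $y\mapsto P_i(\kappa_i\oplus B(y))$ form a $k$-sparse program over $\bits^\ell$. Its expectation under $Y$ is within $\delta$ of $M_1\cdots M_m$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
\norm{\EE_\kappa[M_1\cdots M_m]-T_1\cdots T_m}\le 2^{1-K}.
\end{equation}

The matrix $E_i$ depends only on $\kappa_i$. It vanishes if layer $i$ is not active, and it has mean zero if $\kappa_i$ is uniform. We can write $T_i=\EE_z P_i(\kappa_i\oplus z)$ for a uniform $z$. So each entry of $E_i$ is a linear combination of elementary functions of $\kappa_i$, with coefficients of total absolute value at most $2$. The square of an entry is such a combination with total at most $4$.

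For a set $S$ of active layers, let $Q_S$ be the product $T_1\cdots T_m$ with $T_i$ replaced by $E_i$ for each $i\in S$. Then $M_1\cdots M_m=\sum_S Q_S$. Group the sets of size at least $j$ according to their $j$ smallest elements. This gives
\begin{equation}\label{eq:expansion}
M_1\cdots M_m-T_1\cdots T_m=\sum_{1\le|S|<j}Q_S+\sum_{|S|=j}Q'_S ,
\end{equation}
where $Q'_S$ is $Q_S$ with $T_i$ replaced by $M_i$ for every $i>\max S$.

Consider first a set with $1\le|S|<j$. Write each $E_i$ as the sum of its $w^2$ entries times matrices with a single $1$. All remaining factors have norm $1$, so
\[
\norm{\EE Q_S}\le\sum_{(u_i,v_i)_{i\in S}}\Bigl|\EE\prod_{i\in S}(E_i)_{u_iv_i}\Bigr|\le(2w^2)^{|S|}\eta .
\]
For the last step, each expectation would be zero if the shifts were uniform and independent. By adequacy it differs from zero by at most $2^{|S|}\eta$.

Now consider a set with $|S|=j$. The matrices $T_i$ and $M_i$ are stochastic, so $\norm{Q'_S}\le\prod_{i\in S}\norm{E_i}$. If $\kappa_i$ is uniform, Lemma~\ref{lem:fourier}(1) gives
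\[
\EE\norm{E_i}_F^2\le\beta^2\sum_{u,v}(T_i)_{uv}=w\beta^2 .
\]
The function $\prod_{i\in S}\norm{E_i}_F^2$ is a combination of products of elementary functions, with coefficients of total absolute value at most $(4w^2)^j$. By adequacy,
\[
\EE\prod_{i\in S}\norm{E_i}_F^2\le(w\beta^2)^j+(4w^2)^j\eta .
\]
Using $\norm{E_i}^2\le w\norm{E_i}_F^2$ and the Cauchy--Schwarz inequality, we get
\[
\EE\norm{Q'_S}\le(w\beta)^j+(2w^2)^j\sqrt\eta .
\]

Put $q=e\max\{1,k/j\}$. The number of sets of at most $j$ active layers is at most $q^j$, and $2qw^2\le 2^{\ell/8}$ by~\eqref{eq:conditions}. Summing over~\eqref{eq:expansion}, the left side of~\eqref{eq:goal} is at most
\[
(qw\beta)^j+(2qw^2)^j\sqrt\eta\le 2^{-j\ell/8}+2^{j\ell/8}\cdot 2^{-2K}=2^{1-K}. \qedhere
\]
\end{proof}

\subsection{Halving the Alphabet}\label{sec:halve}

When the symbols are only twice as long as the noise seeds, small-bias shifts are adequate.

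\begin{lemma}\label{lem:halve}
Let $K$ and $\ell$ be powers of two with $32\le\ell\le 4K$. Assume that $m\le 2^K$ and
\[
6w^2\max\{1,k\ell/(8K)\}\le 2^{\ell/8}.
\]
Suppose a generator with seed length $s$ $\delta$-fools all $k$-sparse width-$w$ length-$m$ BPs over $\bits^\ell$. Then there is a generator with seed length $s+48K$ that fools the same class over $\bits^{2\ell}$ with error $\delta+2^{1-K}$.
\end{lemma}

\begin{proof}
Let $\kappa=B_{48K,\,2\ell m}(U)$, split into $m$ strings of length $2\ell$. This string is $2^{-12K}$-biased. A product of at most $j=8K/\ell$ elementary functions takes values in $\bits$ and depends on at most $2\ell j=16K$ bits. By Lemma~\ref{lem:fourier}(2), $\kappa$ is $(j,2^{-4K})$-adequate for every program over $\bits^{2\ell}$. Since $\ell\ge32$, we have $2\ell\le 2^{\ell/4}$. Apply Proposition~\ref{prop:noise} with $N=2\ell$, and with $Y$ the output of the given generator.
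\end{proof}

\subsection{The Base Generator}\label{sec:base}

\paragraph{Parameters.}
From here on, fix $n,w,R,\eps$ as in Theorem~\ref{thm:main}. Let $C$ be a large absolute constant. Let $K$, $\lambda$ and $t$ be the smallest powers of two (possibly $2^0$) that satisfy
\[
K\ge C\log(n/\eps),\qquad
\lambda\ge\log R,\qquad
t\ge\min\{\log K,\ (\log n)/\lambda\}.
\]
Define
\[
r=2^\lambda,\qquad m=r^t,\qquad \ell_0=64\lambda,\qquad g=64\lambda t,\qquad k=\frac{8Kr}{g},\qquad W=w^2+1 .
\]
One level of the construction will merge $r$ symbols of $g$ bits each, and a block will consist of $t$ levels. We will use the following consequences:
\[
\max\{w,16\}\le r\le R^2,\qquad
W\le 2r^2,\qquad
t\le 2\log K,\qquad
\lambda t\le 2\log n .
\]
In particular $256\le g\le 8K$ and $m\le 2^K$, and $k$ is an integer.

\begin{definition}[Base generator]\label{def:base}
A \emph{base generator} is a generator that $2^{-8K}$-fools all $k$-sparse width-$W$ length-$m$ BPs over $\bits^{\ell_0}$.
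\end{definition}

\begin{lemma}\label{lem:base}
There is $a=O(Kr^{70})$ and a family of generators $\Gamma_X$, $X\in\bits^a$, with seed length $O(K)$, such that $\Gamma_X$ is a base generator for all but a $2^{-K}$ fraction of the strings $X$. Each output symbol of $\Gamma_X$ is computable in time $\poly(r,K)$.
\end{lemma}

\begin{proof}
Let $H\colon\bits^N\to(\bits^{\ell_0})^m$ be a $k$-wise independent generator. We may take
\[
N=O(k(\ell_0+\log m))=O(kg)=O(Kr).
\]
The generator $H$ fools $k$-sparse programs with no error. We shorten its seed by sampling.

Let $\mathcal F$ be the set of acceptance functions of the programs in Definition~\ref{def:base}. A function in $\mathcal F$ is determined by four pieces of data: the active positions; the state in which the first of them is entered; for each active position, a map from (state, symbol) to the state at the next active position, or at the end; and the accepting set. Hence
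\begin{align*}
\log|\mathcal F|
&\le k\log(m+1)+\log W+k\,2^{\ell_0}W\log W+W\\
&\le Kr/4+4r^2+Kr^{69}/8\ \le\ Kr^{69}.
\end{align*}
Here we used $k\le Kr/32$ and $2^{\ell_0}=r^{64}$.

Put $d=2r^{69}$, $\alpha=2^{-8K-1}$ and $M=2^{18K+2}d$. Let $X$ be the seed of a $d$-wise independent sequence $z_1,\dots,z_M\in\bits^N$. Then $a=O(d(N+\log M))=O(Kr^{70})$. Define
\[
\Gamma_X(i)=H(z_i),\qquad i\in[M].
\]
The seed length is $\log M=O(K)$. Call $X$ \emph{good} if
\begin{equation}\label{eq:good}
\Bigl|\frac1M\sum_{i}f(H(z_i))-\EE f(H(U))\Bigr|\le\alpha
\qquad\text{for all }f\in\mathcal F .
\end{equation}
For a good $X$, the generator $\Gamma_X$ is a base generator. By Lemma~\ref{lem:tail}, a fixed $f$ violates~\eqref{eq:good} with probability at most $(2^{-2K})^{d/2}=2^{-2Kr^{69}}$. A union bound over $\mathcal F$ completes the proof.
\end{proof}

\subsection{A Generator for One Block}\label{sec:block}

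Fix any base generator, with seed length $\sigma\le K^2$. It fools \emph{all} programs in its class. So we may use it many times, with independent seeds, even though the programs it meets depend on its other uses. We first extend it to longer symbols.

\begin{lemma}\label{lem:sparse}
There is a generator with seed length $\sigma+O(K\log t)$ that $2^{-4K}$-fools all $k$-sparse width-$W$ length-$m$ BPs over $\bits^g$.
\end{lemma}

\begin{proof}
Starting from the base generator, apply Lemma~\ref{lem:halve} for $\ell=\ell_0,2\ell_0,\dots,g/2$. Use width $W$, and use $8K$ in place of $K$. There are $\log t$ steps. In each of them $k\ell/(64K)=r\ell/(8g)\le r$, and
\[
6W^2r\le 24r^5\le r^8=2^{\ell_0/8}\le 2^{\ell/8},
\]
so the lemma applies. The total error is at most $(1+2\log t)2^{-8K}\le 2^{-4K}$.
\end{proof}

The next proposition is the central step. It passes from sparse programs to arbitrary ones, and the alphabet does not grow from one level to the next.

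\begin{proposition}\label{prop:levels}
For every $0\le i\le t$, there is a generator $F_i$ with seed length $g+i\bigl(\sigma+O(K\log t)\bigr)$ that fools all width-$w$ length-$r^i$ BPs over $\bits^g$ with error $i\cdot 2^{1-K}$.
\end{proposition}

\begin{proof}
Let $F_0$ be the identity, and suppose that $F_i$ has been constructed for some $i<t$. Let $P$ have length $r^{i+1}$. Split its layers into $r^i$ groups of $r$ consecutive layers, and regard each group as one layer. This gives a width-$w$ length-$r^i$ program $\bar P$ over $\bits^{rg}$.

Let $\kappa$ consist of the first $r^{i+1}$ symbols produced by Lemma~\ref{lem:sparse}, grouped in the same way. Put $j=8K/g$, so that $k=jr$. We claim that $\kappa$ is $(j,2^{-4K})$-adequate for $\bar P$.

Fix a set $S$ of at most $j$ groups, and an elementary function for each of them. Their product is the acceptance function of the following program over $\bits^g$. Its states are $[w]^2\cup\{\bot\}$. The state $\bot$ is absorbing and is the only rejecting state, and the start state is any other state. Outside the groups in $S$, every layer is the identity. Consider a group in $S$ whose elementary function has data $z,z',u,v,u',v'$. On entering the group, the program treats every state other than $\bot$ as $(u,u')$. It then runs two copies of the $r$ layers of $P$, on the symbols shifted by the corresponding parts of $z$ and of $z'$. In the last layer of the group it moves to $\bot$, unless the two copies end in $(v,v')$.

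This program has width $W$ and at most $jr=k$ active layers. So Lemma~\ref{lem:sparse} proves the claim.

Now apply Proposition~\ref{prop:noise} to $\bar P$, with $\ell=g$, $N=rg$, sparsity $r^i$, and $Y=F_i(U)$. The conditions~\eqref{eq:conditions} hold because
\[
rg\le 2^{g/64}\cdot 2^{g/8}\le 2^{g/4}
\qquad\text{and}\qquad
6w^2r^i\le r^{t+3}\le r^{8t}=2^{g/8}.
\]
The resulting string does not depend on $P$, and we take it as the output of $F_{i+1}$. The error grows by $2^{1-K}$, and the seed grows by the seed length in Lemma~\ref{lem:sparse}.
\end{proof}

Only now, once for the whole block, do we pay for long symbols.

\begin{lemma}\label{lem:block}
There is a generator $F$ with seed length
\[
\tau=O\bigl(t\sigma+Kt\log(2t)+K\log K\bigr)
\]
that fools all width-$w$ length-$m$ BPs over $\bits^{8K}$ with error $K2^{1-K}$.
\end{lemma}

\begin{proof}
Starting from $F_t$, apply Lemma~\ref{lem:halve} with sparsity $m$, for $\ell=g,2g,\dots,4K$. Its condition holds since $6w^2m\le r^{t+3}\le 2^{g/8}\le 2^{\ell/8}$. There are $\log(8K/g)\le\log K$ steps. The total error is at most $(t+\log K)2^{1-K}\le K2^{1-K}$.
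\end{proof}

\subsection{The Recursion}\label{sec:recursion}

It remains to combine the blocks. Here the noise seeds have $8K$ bits, so a single shift can be shared by all blocks.

\begin{proposition}\label{prop:reduction}
Given a base generator with seed length $\sigma\le K^2$, there is a generator with seed length
\[
O\!\left((\sigma+K\log\log K)\cdot\frac{\log n}{\log R}\right)
\]
that $\eps$-fools all length-$n$ width-$w$ BPs. Each of its output bits is computable in time $\poly(R,K)$, with oracle access to the symbols of the base generator.
\end{proposition}

\begin{proof}
Suppose first that $m\ge n$. Output the first bit of each of the first $n$ symbols of $F_t$. The error is at most $t2^{1-K}\le\eps$. Since $t\le 2(\log n)/\lambda$ and $t\le 2\log K$, the seed length is as claimed.

Suppose now that $m<n$. Then $t<(\log n)/\lambda$, so $t\ge\log K$ by the choice of $t$. Hence $\tau=O\bigl(t(\sigma+K\log\log K)\bigr)$. Let $D$ be the least integer with $m^D\ge n$. Note that $D\le 2(\log n)/(\lambda t)$.

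For $0\le i\le D$, we define a generator $G_i$ that outputs $m^i$ symbols of $8K$ bits. Let $G_0$ be the identity. The seed of $G_{i+1}$ consists of a seed $y$ of $G_i$ and a string $\kappa\in\bits^\tau$. For $v\in[m^i]$, the $v$-th block of $m$ output symbols is
\[
F\bigl(\kappa\oplus B_{8K,\tau}(G_i(y)_v)\bigr).
\]
This is well defined because $\tau\le\poly(K)\le 2^{2K}$.

Let $\delta_i$ be the error of $G_i$ for width-$w$ programs over $\bits^{8K}$, so that $\delta_0=0$. Let $i<D$ and let $P$ have length $m^{i+1}$. Composing each block of $P$ with $F$ gives a program $\bar P$ of length $m^i<n$ over $\bits^\tau$. By Lemma~\ref{lem:block}, and by replacing one stochastic factor at a time,
\[
\norm{\EE\bar P(U)-\EE P(U)}\le nK2^{1-K}.
\]
Apply Proposition~\ref{prop:noise} to $\bar P$, with $\ell=8K$, $j=1$, sparsity $m^i$, and $Y=G_i(U)$. The shifts $(\kappa,\dots,\kappa)$ are $(1,0)$-adequate, since each coordinate is uniform. The second condition in~\eqref{eq:conditions} holds since $6w^2m^i\le 6n^3\le 2^K$. Therefore
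\[
\delta_{i+1}\le\delta_i+2^{1-K}+nK2^{1-K}.
\]
As $D\le n$, we get $\delta_D\le 4n^2K2^{-K}\le\eps$. Output the first bit of each of the first $n$ symbols of $G_D$. The seed length is $8K+D\tau$, which is within the claimed bound.

Finally, consider the running time. In each construction above, one output symbol is obtained from one symbol of each of the generators it was built from, together with $\poly(r,K)$ bits of small-bias strings. Unwinding the constructions, each independent part of the seed is used at most once. There are $\poly(K)$ parts, so the time is $\poly(r,K)=\poly(R,K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G_X$ be the generator of Proposition~\ref{prop:reduction}, built from the generator $\Gamma_X$ of Lemma~\ref{lem:base}. Here $\sigma=O(K)$ and $K=\Theta(L)$, which gives the seed length. The advice has $O(Kr^{70})=O(R^{140}L)$ bits. The generator $G_X$ $\eps$-fools all length-$n$ width-$w$ BPs whenever $X$ is good, and the fraction of strings that are not good is at most $2^{-K}\le\eps$.
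\end{proof}

\section{Finding the Advice}\label{sec:advice}

Checking directly that $G_X$ fools all programs of length $n$ would take space at least the length of a description of one such program. The condition~\eqref{eq:good} is much cheaper to check.

\begin{lemma}\label{lem:search}
A good string $X$ can be found deterministically in space $\poly(R,L)$.
\end{lemma}

\begin{proof}
Enumerate the strings $X\in\bits^a$. For each, enumerate the descriptions of functions in $\mathcal F$ that were counted in the proof of Lemma~\ref{lem:base}. They have $O(Kr^{69})$ bits. Compute both averages in~\eqref{eq:good} exactly, by running over $[M]$ and over $\bits^N$. Evaluating $f$ requires at most $k$ symbols of $H$. Output the first $X$ that passes every check. One exists by Lemma~\ref{lem:base}.
\end{proof}

Together with Theorem~\ref{thm:main}, this proves Theorem~\ref{thm:informal}. We record two cases, obtained with $R=\lceil\log^c n\rceil$ and $R=\lceil 2^{\log^\gamma n}\rceil$.

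\begin{corollary}\label{cor:polylog}
For every constant $c\ge1$, there is a PRG for length-$n$ BPs of width $\log^c n$, with error $n^{-c}$ and seed length
\[
O\!\left(\log^2 n\cdot\frac{\log\log\log n}{\log\log n}\right),
\]
that is computable deterministically in space $\polylog(n)$.
\end{corollary}

\begin{corollary}\label{cor:subpoly}
For all constants $0<\gamma<1$ and $c\ge1$, there is a PRG for length-$n$ BPs of width $2^{\log^\gamma n}$, with error $n^{-c}$ and seed length $O(\log^{2-\gamma}n\cdot\log\log\log n)$, that is computable deterministically in space $2^{O(\log^\gamma n)}$.
\end{corollary}

In particular, the acceptance probability of a polylogarithmic-width BP can be estimated to within $1/\poly(n)$ from $n^{o(\log n)}$ non-adaptive black-box queries, deterministically and in polylogarithmic space.

\begin{remark}\label{rem:narrow}
\normalfont
When $w\le(\log n)^{1/200}$, we may take $R=\lceil(\log n)^{1/200}\rceil$. The advice is then shorter than the bound on $s$, so it can be drawn as part of the seed, at the price of doubling the error. No search is needed, and the generator runs in polynomial time. This is a by-product. Our concern is with widths of $\log n$ and above, where the advice is longer than the seed.
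\end{remark}

\section{What Remains Open}\label{sec:open}

The advice enters only through Definition~\ref{def:base}, and Proposition~\ref{prop:reduction} accepts any base generator. Take $\eps=1/\poly(n)$ and any $R\ge\max\{w,\log n\}$. A polynomial-time base generator with seed length $o(K\log R)$ would then give a polynomial-time PRG with seed length $o(\log^2 n)$ for width $w$.

For polylogarithmic width, this is a statement about small objects. The tests read $\polylog(n)$ symbols of $O(\log\log n)$ bits each, and have $\polylog(n)$ states. What makes them hard is that their descriptions are longer than the seed, while the error must be exponentially small in $K$. We do not know how to fool them without a search.

Polynomial width needs a different idea. The advice in Lemma~\ref{lem:base} pays for a union bound over the tests, and the description of a single test is already longer than the width.

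\section{Acknowledgment and AI Disclosure}

This paper was written by an AI model. The question was prompted by the work of Cohen, Doron, and Goldgraber~\cite{CDG26}. The sources of the ideas that we borrow are listed in Section~\ref{sec:related}.

\appendix

\section{Missing Proofs}\label{sec:missing}

\begin{proof}[Proof of Lemma~\ref{lem:fourier}]
Write $f=\sum_\alpha\hat f(\alpha)\chi_\alpha$, where $\chi_\alpha(x)=(-1)^{\langle\alpha,x\rangle}$. Then
\[
\EE_Z f(\kappa\oplus Z)-\EE f(U)=\sum_{\alpha\ne0}\hat f(\alpha)\,\EE[\chi_\alpha(Z)]\,\chi_\alpha(\kappa).
\]
By Parseval's identity, the mean square of this expression over $\kappa$ is at most $\beta^2\,\EE f(U)^2$, where the square is inside the expectation. Since $f^2\le f$, the first item follows.

For the second item, set $\kappa=0$. At most $2^q$ coefficients are nonzero, and their squares sum to at most $1$. So their absolute values sum to at most $2^{q/2}$.
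\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
The $d$-th moment of $\sum_i(Z_i-\mu)$ is the same as for fully independent variables, so we may compute it under full independence. Let $Z'_i$ be independent copies of the $Z_i$, and let $\xi_i$ be independent uniform signs. By Jensen's inequality and symmetry,
\[
\EE\Bigl(\sum_i(Z_i-\mu)\Bigr)^d\le\EE\Bigl(\sum_i\xi_i(Z_i-Z'_i)\Bigr)^d .
\]
Expand the right side. A sequence of $d$ indices contributes only if every index appears in it an even number of times, and then it contributes at most $1$. Such a sequence is obtained by pairing up the $d$ positions and giving each pair an index. So there are at most $(d-1)!!\,M^{d/2}\le(dM)^{d/2}$ of them. Markov's inequality now gives the claim.
\end{proof}

\end{document}
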